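# The Zilber dichotomy for regular types in partial differential fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every regular type in $\mathrm{DCF}_{0,m}$ is either locally modular or nonorthogonal to the generic type of a definable field. This settles the problem left open by Moosa, Pillay and Scanlon. We prove the same dichotomy for partial differential fields with a generic automorphism. No finiteness of rank or dimension is assumed. The main new ingredient is a rigidity theorem for tensor products of $D$-modules.

## 1. Introduction

Let $(\mathbb U,\Delta)$ be a saturated differentially closed field of characteristic zero with $m$ commuting derivations. Its theory $\mathrm{DCF}_{0,m}$ is $\omega$-stable, so the regular types are the building blocks of all types. A *foliation* is a $\mathbb U$-subspace $\mathfrak g$ of $\mathbb U\Delta$ closed under the Lie bracket. Its first integrals form a definable field
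$$\mathbb U^{\mathfrak g}=\{f\in\mathbb U:\mathfrak gf=0\}.$$
Zilber's principle predicts that these fields account for all regular types that are not locally modular.

### Previous results

- For $m=1$ the prediction is a theorem of Hrushovski and Sokolović [HS]. Pillay and Ziegler [PZ] reproved it through the canonical base property. Both methods need finite transcendence degree.
- León Sánchez [LS1] constructed the theory $\mathrm{DCF}_{0,m}\mathrm A$ of partial differential fields with a generic automorphism. He proved the dichotomy there for finite-dimensional types of rank one.
- For rank one, the dimension hypothesis was removed by Bustamante [Bu] in $\mathrm{DCF}_{0,1}\mathrm A$ and by León Sánchez [LS2] in $\mathrm{DCF}_{0,m}$. Infinite-dimensional types of rank one do exist [Kw].
- For arbitrary regular types, the best result is due to Moosa, Pillay and Scanlon [MPS, Theorem 3.17]. A regular type that is not locally modular is nonorthogonal to the regular generic type of a definable *subgroup of the additive group*.

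The last theorem leaves open whether the group can be replaced by a field. There are many more such groups than fields: Süer [Su] found additive groups whose regular generic types are orthogonal to all fields, and proved local modularity in examples coming from the heat equation. To our knowledge the general problem was open for every $m\ge2$.

### New results

**Theorem A.** *A stationary regular type in $\mathrm{DCF}_{0,m}$ is either locally modular or nonorthogonal to the generic type of $\mathbb U^{\mathfrak g}$ for a unique foliation $\mathfrak g$. The nonorthogonality classes of non-locally-modular regular types correspond bijectively to the foliations.*

**Theorem B.** *A regular type in $\mathrm{DCF}_{0,m}\mathrm A$ is either locally modular or nonorthogonal to a generic type of a field $\mathbb U^{\mathfrak g}$ or $\mathbb U^{\mathfrak g}\cap\mathrm{Fix}(\sigma^r)$. In the second case $\mathfrak g$ has finite period $r$ under $\sigma$.*

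Both rest on a theorem about canonical bases in every dimension. The *$\Delta$-type* of a tuple is the degree of its Kolchin polynomial, taken to be $-1$ for algebraic tuples. Let $\Sigma_\tau$ be the family consisting of all types of $\Delta$-type less than $\tau$ and all fields $\mathbb U^{\mathfrak g}$ with $\mathfrak g$ of codimension $\tau$. We write $\downarrow$ for independence.

**Theorem C.** *Let $K\subseteq L$ be differential fields, and let $a$ have $\Delta$-type at most $\tau$ over $K$, where $0\le\tau\le m$. There is a finite tuple $c$ such that:*

1. *$c$ has $\Delta$-type less than $\tau$ over $L$;*
2. *$a\downarrow_{Kc}Ld$ for every tuple $d$ of $\Delta$-type less than $\tau$ over $L$;*
3. *$\mathrm{tp}(c/Ka)$ is $\Sigma_\tau$-analysable.*

The fields come from a statement about linear equations. Let $D=\mathbb U[\Delta]$ be the ring of linear differential operators. It acts on tensor products over $\mathbb U$ by the Leibniz rule.

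**Theorem D.** *Let $M,N$ be finitely generated $D$-modules all of whose nonzero submodules have dimension $\tau$. Suppose $0\ne b\in M\otimes_{\mathbb U}N$ and $\dim Db\le\tau$. Then some nonzero element of $N$ is killed by a foliation of codimension $\tau$.*

The element $b$ is a bilinear differential expression in the solutions of two linear systems, each depending on functions of $\tau$ variables. The theorem says that its values satisfy a system of the same dimension only when a field of first integrals is present. It is analogous to the linear Kneser theorem of [HLX].

We prove Theorem D in §3. In §4 we apply it to the second fundamental form of a family of linear systems. In §5 we recover canonical bases by iterating a Gauss map. Theorems A and B follow in §§6–7. The idea of linearising canonical bases comes from [PZ] and [MPS], but we do not use their theorems.

## 2. Preliminaries

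A *$\Delta$-field* is a small differential subfield of $\mathbb U$. Fix $\tau$ with $0\le\tau\le m$.

### 2.1. Modules

Put $D_K=K[\Delta]$, a Noetherian ring, and $M_E=E\otimes_KM$. Let $M$ be a finitely generated left $D_K$-module. For large $k$, the derivatives of order at most $k$ of a finite generating set span a space whose dimension is a polynomial $h(k)$. Set
$$\dim M=\deg h,\qquad e(M)=\lim_{k\to\infty}\tau!\,h(k)/k^\tau\in\mathbb N\cup\{\infty\}.$$
For arbitrary $M$, let $e(M)$ be the supremum over finitely generated submodules. Then $e$ is additive in exact sequences and invariant under extension of scalars. Call $M$

- *negligible* if $e(M)=0$;
- *pure* if $e(M)<\infty$ and $M$ has no nonzero negligible submodule;
- *critical* if it is finitely generated, $0<e(M)<\infty$, and every proper quotient is negligible.

Critical modules are pure. Let $M^{\rm neg}$ be the largest negligible submodule of $M$.

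A finitely generated $M$ with $e(M)<\infty$ has a *critical series* $M^{\rm neg}=M_0\subset\dots\subset M_r=M$, with critical quotients. To obtain one, take a maximal submodule with non-negligible quotient and induct on $e$. Compare [CS].

### 2.2. Fields of definition

Let $M$ be a $D_K$-module and $R\subseteq M_{\mathbb U}$ a submodule. Choose a $K$-basis $\mathcal B$ of $M$ and a subset $\mathcal B_0$ mapping to a basis of $M_{\mathbb U}/R$. Then $R$ is spanned by uniquely determined elements
$$r_\mu=\mu-\sum_{s\in\mathcal B_0}c_{\mu s}s\qquad(\mu\in\mathcal B).\tag{1}$$
The field $E=K(c_{\mu s})$ is the smallest extension of $K$ such that $R$ is spanned by $R\cap M_E$. We call it the *field of definition of $R$ over $K$*.

It is a $\Delta$-field. Indeed, modulo $R$ we have $\sum\delta(c_{\mu s})s\equiv\delta\mu-\sum c_{\mu s}\delta s$, and the right side is congruent to an $E$-combination of $\mathcal B_0$.

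If $R$ is invariant under $\mathrm{Aut}(\mathbb U/K)$, then $E=K$. Taking $R=(M_{\mathbb U})^{\rm neg}$ shows that $M_{\mathbb U}$ is pure whenever $M$ is.

### 2.3. Differentials and solutions

For $\Delta$-fields $K\subseteq E$, the space $\Omega_{E/K}$ of Kähler differentials is a $D_E$-module with $\delta(df)=d(\delta f)$. A tower $K\subseteq E\subseteq F$ gives an exact sequence
$$0\to F\otimes_E\Omega_{E/K}\to\Omega_{F/K}\to\Omega_{F/E}\to0.\tag{2}$$
The $\Delta$-type of a finite tuple $a$ over $K$ is $\dim\Omega_{K\langle a\rangle/K}$ [Jo].

For a set $A$, put $e(A/K)=e(\Omega_{K\langle A\rangle/K})$. This is additive in towers. It does not increase under base extension and is preserved by independent base extension. We call $A$ *negligible over $K$* if $e(A/K)=0$. For finite tuples this means $\Delta$-type less than $\tau$.

A *solution* of a finitely generated $D_K$-module $M$ is a $D_K$-linear map $g:M\to\mathbb U$. We identify it with its values on generators, and with its linear extension to $M_{\mathbb U}$. Let $K(g)$ be the $\Delta$-field generated by $K$ and $g(M)$. The map $u\mapsto d(g(u))$ induces a surjection
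$$M_{K(g)}\to\Omega_{K(g)/K}.\tag{3}$$
It is bijective exactly when $g$ sends a $K$-basis to an algebraically independent family. We then call $g$ *generic over $K$*.

Generic solutions exist, because the fraction field of $\mathrm{Sym}_KM$ embeds in $\mathbb U$. Hence no nonzero element of a finitely generated $D$-module is killed by all solutions.

If $M_{\mathbb U}$ is critical, (3) shows that every nongeneric solution is negligible. By additivity of $e$, a generic solution is then independent from every negligible tuple. So its type is regular.

### 2.4. Foliations

**Fact 2.1** (Frobenius). *Let $\mathfrak g$ be a foliation of codimension $\tau$.*

(a) *There are $x\in(\mathbb U^{\mathfrak g})^\tau$ and $y\in\mathbb U^{m-\tau}$ with nonzero Jacobian. The dual basis $X_1,\dots,X_\tau,Y_1,\dots,Y_{m-\tau}$ of $\mathbb U\Delta$ commutes, and the $Y_j$ span $\mathfrak g$.*

(b) *Every finite-dimensional $\mathfrak g$-stable subspace of a $D$-module has a basis killed by $\mathfrak g$.*

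These follow from the formal Frobenius theorem, using the Taylor embedding $\mathbb U\to\mathbb U[[t_1,\dots,t_m]]$ and existential closedness. We call a basis $X,Y$ as in (a) *adapted* to $\mathfrak g$.

The module $D/D\mathfrak g$ has solution set $\mathbb U^{\mathfrak g}$ and is free of rank one over $\mathbb U[X]$. Its graded module is the coordinate ring of the linear space $\mathfrak g^\perp$. So it is critical, and each nonzero submodule has characteristic variety $\mathfrak g^\perp$.

A *horizontal vector* in a $D$-module is a nonzero element killed by some foliation of codimension $\tau$.

**Lemma 2.2.**

(a) *If $v$ is horizontal, every nonzero submodule of $Dv$ contains a horizontal vector.*

(b) *Submodules $N_i\cong D/D\mathfrak g_i$ of a module, for distinct foliations $\mathfrak g_i$, have direct sum. Hence generic elements of distinct fields $\mathbb U^{\mathfrak g_i}$ are independent.*

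*Proof.* (a) Suppose $\mathfrak gv=0$. The derivatives of $v$ of order at most $k$ span a finite-dimensional $\mathfrak g$-stable space. A nonzero submodule meets one of these spaces nontrivially. Apply Fact 2.1(b) to the intersection.

(b) Order the $N_i$ by increasing dimension. The characteristic variety of $N_k\cap\sum_{i<k}N_i$ lies in $\bigcup_{i<k}\mathfrak g_i^\perp$, which does not contain $\mathfrak g_k^\perp$. So this intersection is zero. For the last assertion, apply this to the modules generated by the differentials of the generic elements. ∎

### 2.5. Model theory

A type is *foreign* to a family $\Sigma$ of partial types if it is orthogonal to all complete extensions of members of $\Sigma$. We understand analysability up to algebraic closure. The following holds in any supersimple theory with elimination of imaginaries; see [Pi, Chapter 7] and [Wa, §3.4].

**Fact 2.3.** *Let $\Sigma$ be automorphism-invariant.*

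(a) *If $\mathrm{tp}(a/K)$ is not foreign to $\Sigma$, there is $a'\in\mathrm{acl}(Ka)\setminus\mathrm{acl}(K)$ whose type over $K$ is $\Sigma$-internal. Consequently, a type is $\Sigma$-analysable if none of its nonalgebraic extensions is foreign to $\Sigma$.*

(b) *A type foreign to $\Sigma$ is foreign to every $\Sigma$-analysable type.*

## 3. Proof of Theorem D

### 3.1. Adjusting a filtration

Fix a commuting basis $\partial_1,\dots,\partial_m$ of $\mathbb U\Delta$ and a weight $w\in\mathbb N^m$. Let $D_k$ be the span of the $\partial^\alpha$ with $w\cdot\alpha\le k$. Write $\operatorname{ord}P$ and $\operatorname{in}(P)$ for the resulting order and symbol. The ring
$$\operatorname{gr}D=\mathbb U[\partial_i:w_i=0][\xi_i:w_i>0]$$
is a Noetherian domain.

A filtration $(F_k)_{k\in\mathbb Z}$ of a $D$-module $M$ is *good* if it is exhaustive, vanishes for $k\ll0$, satisfies $D_jF_k\subseteq F_{j+k}$, and has finitely generated graded module. A good filtration restricts to a good filtration on each submodule. So for every $v\in M$ there is $c$ with
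$$F_k\cap Dv\subseteq D_{k+c}\,v\quad\text{for all }k.\tag{4}$$

If $w$ is positive, $\operatorname{gr}D$ is commutative, and the support of $\operatorname{gr}M$ is the *characteristic variety* $\mathrm{Ch}_w(M)\subseteq\mathbb U^m$. We use its standard properties. It is independent of the good filtration, is stable under weighted scaling, and has dimension $\dim M$. In a short exact sequence, the variety of the middle term is the union of the other two. Finally, $\mathrm{Ch}_w(Dv)$ is the zero set of the symbols of the operators killing $v$.

The next lemma is an elementary substitute for microlocalisation.

**Lemma 3.1.** *Let $T\ni1$ be a multiplicative set of nonzero homogeneous elements of $\operatorname{gr}D$, such that the $T$-torsion of every $\operatorname{gr}D$-module is a submodule. Put $S=\{P:\operatorname{in}(P)\in T\}$. Let $M$ be finitely generated, and suppose no element of $S$ kills a nonzero element of $M$.*

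*Then for every finite-dimensional subspace $V\subseteq M$ there is a good filtration for which $\operatorname{gr}V$ injects into $\operatorname{gr}M/(T\text{-torsion})$.*

*Proof.* Start with a good filtration $F^0$ and define
$$F^{j+1}_k=\{v\in F^j_{k+1}:\text{ the class of }v\text{ in }F^j_{k+1}/F^j_k\text{ is }T\text{-torsion}\}.$$
Since the torsion is a graded submodule, $F^{j+1}$ is compatible with the filtration of $D$. It is good, because $F^j_k\subseteq F^{j+1}_k\subseteq F^j_{k+1}$ and the Rees ring of $D$ is Noetherian.

If $v\in F^{j+1}_k$, some $P\in S$ satisfies $Pv\in F^j_{k+\operatorname{ord}P}$. By induction, if $v\in F^j_k$, some $P\in S$ satisfies $Pv\in F^0_{k+\operatorname{ord}P}$.

Let $v\neq0$, and take $c$ as in (4) for $F^0$. If $v\in F_k^j$ with $k<-c$, we get $Pv=P'v$ with $P\in S$ and $\operatorname{ord}P'<\operatorname{ord}P$. Then $P-P'\in S$ kills $v$, which is impossible.

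So the nested subspaces $V\cap\bigcup_jF^j_k$ have zero intersection. As $V$ is finite-dimensional, they vanish for $k\ll0$. Also $V\subseteq F^0_k$ for $k\gg0$. Hence for large $j$ we have $V\cap F^j_k=V\cap F^{j+1}_k$ for all $k$. This says that $F^j$ has the required property. ∎

### 3.2. Characteristic varieties are linear

**Lemma 3.2.** *Let $M,N$ be critical, and let $0\ne b\in M\otimes N$ satisfy $\dim Db\le\tau$. For every commuting basis and every positive weight $w$, each $\tau$-dimensional component of $\mathrm{Ch}_w(M)$ is a linear subspace.*

*Proof.* Let $Z,Z'$ be $\tau$-dimensional components of $\mathrm{Ch}_w(M)$ and $\mathrm{Ch}_w(N)$. Choose finite-dimensional subspaces $V,V'$ with $b\in V\otimes V'$.

Let $\mathfrak p$ be the ideal of $Z$, and $T$ the set of homogeneous polynomials outside $\mathfrak p$. For $0\ne v\in M$, the quotient $M/Dv$ is negligible, so $Z\subseteq\mathrm{Ch}_w(Dv)$. Thus Lemma 3.1 applies. It gives a good filtration such that $\operatorname{gr}V$ injects into $M'=\operatorname{gr}M/(T\text{-torsion})$.

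An associated prime of $M'$ is homogeneous and disjoint from $T$, so it lies in $\mathfrak p$. It equals $\mathfrak p$, since $\mathfrak p$ is minimal in the support of $\operatorname{gr}M$. Therefore $M'$ embeds in the finite-length module $M'_{\mathfrak p}$. It thus has a finite filtration whose factors embed in the function field $\mathbb U(Z)$. Construct $N'$ in the same way from $Z'$ and $V'$.

As a module over $\mathbb U[\xi,\xi']$, the product $M'\otimes N'$ has a finite filtration whose factors embed in $\mathbb U(Z)\otimes\mathbb U(Z')$. This ring is a domain, because $\mathbb U$ is algebraically closed. So a polynomial killing a nonzero element of $M'\otimes N'$ vanishes on $Z\times Z'$.

Give $M\otimes N$ the tensor product filtration. Its graded module is $\operatorname{gr}M\otimes\operatorname{gr}N$, on which the symbol of $\partial_i$ acts as $\xi_i+\xi'_i$. The symbol of $b$ is a nonzero element of $\operatorname{gr}V\otimes\operatorname{gr}V'$, so it survives in $M'\otimes N'$. If $Pb=0$, this symbol is killed by $\operatorname{in}(P)(\xi+\xi')$. We conclude that
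$$Z+Z'\subseteq\mathrm{Ch}_w(Db).$$

The closure of $Z+Z'$ is therefore irreducible of dimension at most $\tau$. It contains $Z$ and $Z'$, since both contain $0$. Hence $Z=Z'$ and $Z+Z\subseteq Z$. A Zariski-closed set containing all positive integer multiples of a point contains the line they span. So $Z$ is linear. ∎

### 3.3. Absence of slopes

Linearity for the order filtration is not enough, as the heat equation shows. We now use all weights. The argument adapts the computation of slopes by Gröbner bases in [ACG].

Fix a commuting basis $X_1,\dots,X_\tau,Y_1,\dots,Y_{m-\tau}$, with symbols $\xi,\eta$. Call an operator *$X$-dominated* if it has the form
$$P=p(X)+\sum_{|\alpha|<k,\ \beta}c_{\alpha\beta}X^\alpha Y^\beta,$$
where $p\neq0$ is homogeneous of degree $k$ with coefficients in $\mathbb U$.

**Lemma 3.3.** *Let $0<\tau<m$ and let $M$ be critical. Suppose that all $\tau$-dimensional components of $\mathrm{Ch}_w(M)$ are linear for every positive $w$. Suppose also that $\Lambda=\{\eta=0\}$ is a component for $w=(1,\dots,1)$. Then no $X$-dominated operator kills a nonzero element of $M$.*

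*Proof.* Let $v\neq0$, let $I$ be its annihilator, and suppose $I$ contains an $X$-dominated operator. For such an operator put
$$s(P)=\max\Big\{\frac{|\beta|}{k-|\alpha|}:c_{\alpha\beta}\neq0\Big\},$$
with $s(P)=0$ if the set is empty.

Give each $X_i$ weight $t>0$ and each $Y_j$ weight $1$. If $t>s(P)$, the symbol of $P$ is $p(\xi)$. If $t=s(P)$, the symbol still restricts to $p(\xi)$ on $\Lambda$. Since $\Lambda\subseteq\mathrm{Ch}_{(1,\dots,1)}(Dv)$, every $X$-dominated $P\in I$ has $s(P)>1$. Let $s\ge1$ be the infimum of these numbers.

*The infimum is attained.* For real $t>0$, order monomials by weight, then by $X$-degree, then lexicographically. Call this order $\prec_t$, and let $\mathcal L_t$ be the set of leading monomials of elements of $I$. The monomials outside $\mathcal L_t$ form a basis of $D/I$.

Take a finite Gröbner basis of $I$ for $\prec_s$. For $t>s$ close enough to $s$, its members have the same leading monomials for $\prec_t$. Thus $\mathcal L_s\subseteq\mathcal L_t$. Equality follows because both complements are bases.

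There is an $X$-dominated $P\in I$ with $s(P)<t$, and its leading monomial for $\prec_t$ involves only $X$. So some $P_0\in I$ has a $\prec_s$-leading monomial involving only $X$. Then $P_0$ is $X$-dominated and $s(P_0)\le s$. Hence $s=s(P_0)$ is rational and greater than $1$.

*The infimum can be lowered.* Let $w$ be an integral multiple of the weight with $t=s$. The symbol of $P_0$ shows that $\Lambda\not\subseteq\mathrm{Ch}_w(Dv)$.

Let $Z$ be a $\tau$-dimensional component of $\mathrm{Ch}_w(Dv)$. It is linear and stable under weighted scaling. Since $s\ne1$, it is the direct sum of its intersections with $\{\eta=0\}$ and $\{\xi=0\}$. Since $Z\ne\Lambda$, its projection to $\xi$-space is not dense. The same holds for components of smaller dimension.

So a nonzero homogeneous polynomial in $\xi$ alone vanishes on $\mathrm{Ch}_w(Dv)$. By the Nullstellensatz, a power of it is the symbol of some $P_1\in I$. Then $P_1$ is $X$-dominated and $s(P_1)<s$, a contradiction. ∎

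### 3.4. Leading coefficients

Now give the $X_i$ weight $1$ and the $Y_j$ weight $0$, so that $\operatorname{gr}D=\mathbb U[Y][\xi]$. The $X$-dominated operators are those whose symbols lie in the set $T$ of nonzero homogeneous elements of $\mathbb U[\xi]$.

The $T$-torsion of a module is a submodule, since $fu=0$ implies $f^2Y_ju=0$ for $f\in T$. A graded module without $T$-torsion is torsion-free over $\mathbb U[\xi]$.

**Lemma 3.4.** *Let $M,N$ be $D$-modules. Suppose $M$ has an exhaustive filtration by subspaces $F_k$, indexed by $\frac1d\mathbb Z$ for some $d\geq 1$, with $X_iF_k\subseteq F_{k+1}$ and $Y_jF_k\subseteq F_k$. Put $M'=\operatorname{gr}M/(T\text{-torsion})$, and filter $M\otimes N$ by $F_k\otimes N$.*

*Let $H\subseteq M\otimes N$ be a submodule with $e(H)<\infty$, and let $H'$ be the image of $\operatorname{gr}H$ in $M'\otimes N$. Then the smallest subspace $W\subseteq N$ with $H'\subseteq M'\otimes W$ is finite-dimensional and stable under the $Y_j$.*

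*Proof.* On $M'\otimes N$, the symbol $\xi_i$ acts on the first factor only, while $Y_j$ acts by the Leibniz rule.

Suppose $r$ homogeneous elements of $H'$ are independent over $\mathbb U[\xi]$. Their lifts to $H$ are independent over $\mathbb U[X]$, so $r\le e(H)$. Choose a maximal such family. It lies in $M'\otimes W_0$ for some finite-dimensional $W_0$. The image of $H'$ in $M'\otimes(N/W_0)$ is torsion, hence zero. So $W\subseteq W_0$.

Write an element of $H'$ as $\sum\mu_i\otimes v_i$ with the $\mu_i$ linearly independent over $\mathbb U$. The $v_i$ arising in this way span $W$. Applying $Y_j$ shows that $\sum\mu_i\otimes Y_jv_i\in M'\otimes W$. Hence $Y_jv_i\in W$. ∎

*Proof of Theorem D.* If $\tau=m$, take $\mathfrak g=0$. If $\tau=0$, apply Fact 2.1(b) to $N$. Assume $0<\tau<m$.

Take a critical series of $M$, and the least $i$ with $b\in M_i\otimes N$. Passing to $(M_i/M_{i-1})\otimes N$, we may assume $M$ is critical. The same procedure gives a nonzero image of $b$ in $M\otimes N_1$, for some critical subquotient $N_1$ of $N$. So the conclusion of Lemma 3.2 holds for $M$.

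Let $\Lambda$ be a $\tau$-dimensional component of the characteristic variety of $M$ for the order filtration. It is linear. Let $\mathfrak g\subseteq\mathbb U\Delta=\operatorname{gr}_1D$ be the space of linear forms vanishing on $\Lambda$.

Gabber's theorem [Ga] applies to a finitely generated module over a filtered $\mathbb Q$-algebra with commutative Noetherian graded ring. It says that the radical of the annihilator of $\operatorname{gr}M$ is closed under the Poisson bracket. The same then holds for each of its minimal primes $\mathfrak p$. Indeed, choose $h\notin\mathfrak p$ lying in all the other minimal primes, and use $\{hf,hg\}\equiv h^2\{f,g\}\bmod\mathfrak p$ for $f,g\in\mathfrak p$.

On linear forms the Poisson bracket is the Lie bracket. So $\mathfrak g$ is a foliation of codimension $\tau$. Choose an adapted basis $X,Y$.

By Lemma 3.3, we can apply Lemma 3.1 to $M$ with the weight and the set $T$ of this subsection. Do so with a subspace $V$ such that $b\in V\otimes N$. The symbol of $b$ then has nonzero image in $M'\otimes N$. Lemma 3.4, with $H=Db$, gives a nonzero finite-dimensional $\mathfrak g$-stable subspace of $N$. Fact 2.1(b) completes the proof. ∎

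## 4. Families of linear systems

**Proposition 4.1.** *Let $M$ be a finitely generated $D_K$-module with $e(M)<\infty$. Let $R\subseteq M_{\mathbb U}$ be a submodule such that $Q=M_{\mathbb U}/R$ is pure, and let $E$ be its field of definition over $K$. Then $E$ is a finitely generated $\Delta$-field extension of $K$, $e(E/K)<\infty$, and $\mathrm{tp}(E/K)$ is $\Sigma_\tau$-analysable.*

*Proof.* **Step 1: $E\subseteq K(h)$ for a solution $h$ of some $M^n$.**

Finitely many of the elements $r_\mu$ in (1) generate $R$. Their coefficients generate $E$ as a $\Delta$-field over $K$. Let $s_1,\dots,s_n$ be the elements of $\mathcal B_0$ occurring in them.

No nonzero element of $Q$ is killed by all solutions. So there are solutions $h_1,\dots,h_n$ of $Q$ with $\det(h_j(s_k))\ne0$. View them as solutions of $M$. The equations $h_j(\mu)=\sum_kc_{\mu s_k}h_j(s_k)$ give $E\subseteq K(h_1,\dots,h_n)$. By (3), $e(E/K)\le n\,e(M)$.

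**Step 2: the module $\Omega=\mathbb U\otimes_E\Omega_{E/K}$ has a finite filtration in which each factor is negligible or generated by a horizontal vector.**

Put $R_E=R\cap M_E$. Define the second fundamental form
$$\beta:R_E\to\Omega_{E/K}\otimes_E(M_E/R_E),\qquad\sum c_iu_i\mapsto\sum dc_i\otimes\bar u_i,$$
where $c_i\in E$ and $u_i\in M$. It is well defined because $d$ is $K$-linear, and it commutes with $\Delta$. It is $E$-linear because $\sum c_i\bar u_i=0$ for elements of $R_E$. Extending scalars gives a $D$-linear map $\beta:R\to\Omega\otimes Q$.

We have $\beta(r_\mu)=-\sum_sdc_{\mu s}\otimes\bar s$. The $\bar s$ are linearly independent, and the $dc_{\mu s}$ span $\Omega$. Therefore:
$$\text{for every nonzero quotient }N\text{ of }\Omega,\text{ the induced map }R\to N\otimes Q\text{ is nonzero.}\tag{5}$$
Each element of its image generates a module of dimension at most $\tau$, since $e(R)<\infty$.

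By Theorem D, every nonzero pure quotient of $\Omega$ contains a horizontal vector. Every other nonzero quotient contains a nonzero negligible submodule. Since $\Omega$ is Noetherian, we can build the required filtration from the bottom up.

**Step 3: analysability.**

For $K'\supseteq K$, the field of definition of $R$ over $K'$ is $K'E$. By Fact 2.3(a), it suffices to derive a contradiction from the assumption that $\mathrm{tp}(E/K)$ is nonalgebraic and foreign to $\Sigma_\tau$. We may freely replace $(K,E)$ by $(K',K'E)$ when $E\downarrow_KK'$.

Take a critical series of $M^n_{\mathbb U}$. Move it by an automorphism over $K$ so that its parameters are independent from $E$, and adjoin them to $K$. We obtain submodules
$$0=H_0\subseteq H_1\subseteq\dots\subseteq H_r=M^n$$
whose successive quotients are negligible or critical over $\mathbb U$.

Put $K_i=K(h|_{H_i})$. By Step 1, there is a least $i$ such that $E$ depends on $K_i$ over $K$. Choose a conjugate $h'$ of $h|_{H_i}$ over $K_{i-1}$, independent from $E$ over $K_{i-1}$. Then $g=h|_{H_i}-h'$ is a solution of $C=H_i/H_{i-1}$. The field $K_{i-1}(h')$ is independent from $E$ over $K$, and we replace $K$ by it. Now $g$ depends on $E$ over $K$.

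By foreignness, $g$ is not negligible over $K$. So $C_{\mathbb U}$ is critical and $g$ is generic over $K$. It is not generic over $E$, so it is negligible over $E$.

Thus $C_{E(g)}$ embeds in $\Omega_{E(g)/K}$, and its map to $\Omega_{E(g)/E}$ has nonzero kernel. By (2), a nonzero submodule of $C_{\mathbb U}$ embeds in $\Omega$. Intersect it with the first term of the filtration of Step 2 that it meets nontrivially. This gives a nonzero submodule of $C_{\mathbb U}$ embedded in a single factor. That factor is not negligible, because $C_{\mathbb U}$ is pure. By Lemma 2.2(a), $C_{\mathbb U}$ contains a horizontal vector $v$, killed by $\mathfrak g$, say.

After applying an automorphism over $K$, we may assume that $v$ and $\mathfrak g$ are defined over a field $K'$ with $K'\downarrow_KE(g)$. Put $f=g(v)\in\mathbb U^{\mathfrak g}$. Since $g$ is generic over $K'$, the differential $df$ generates a copy of $Dv$. So $f$ is not negligible over $K'$. But it is negligible over $K'E$, because $g$ is. Hence $f$ depends on $E$ over $K'$, contradicting foreignness. ∎

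## 5. Canonical bases

Let $K\subseteq A_0$ and $K\subseteq L$ be $\Delta$-fields with $e(A_0/K)<\infty$. For use in §7, we do not assume finite generation. Define:

- $L'$, the field of elements of $\mathrm{acl}(LA_0)$ that are negligible over $L$;
- $B=\mathrm{acl}(K\cup\mathrm{Cb}(A_0/L'))\subseteq L'$;
- $F=BA_0$ and $Q=\Omega_{F/B}/\Omega_{F/B}^{\rm neg}$.

Inductively, let $A_{n+1}\subseteq F$ be the field of definition over $A_n$ of the kernel of the surjection
$$F\otimes_{A_n}\Omega_{A_n/K}\to Q.$$
Geometrically, we repeatedly adjoin the tangent space to the locus over $B$, ignoring its negligible part.

**Proposition 5.1.**

(a) *$A_0\downarrow_BLd$ for every tuple $d$ negligible over $L$.*

(b) *$B\subseteq\mathrm{acl}(A)$, where $A=\bigcup_nA_n$.*

*Proof.* We use the fact that a canonical base is definable over a Morley sequence of its type.

(a) The canonical base $\mathrm{Cb}(d/\mathrm{acl}(LA_0))$ is definable over conjugates of $d$ over $L$. It is therefore negligible over $L$, so it lies in $L'$. Thus $d\downarrow_{L'}A_0$. Combine this with $A_0\downarrow_BL'$.

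(b) We first prove:
$$\text{if }B_1\supseteq B\text{ and }e(A_0/B_1)=e(A_0/B),\text{ then }A_0\downarrow_BB_1.\tag{6}$$
Let $d$ be a finite tuple from $\mathrm{Cb}(A_0/\mathrm{acl}(B_1))$. It is definable over the union $\bar A$ of some $n$ independent conjugates of $A_0$ over $\mathrm{acl}(B_1)$. Hence
$$e(d/B)=e(\bar A/B)-e(\bar A/B\langle d\rangle)\le n\,e(A_0/B)-n\,e(A_0/B_1)=0.$$
So $d$ is negligible over $L'$, and hence over $L$. Part (a) gives $A_0\downarrow_Bd$. This proves (6).

The kernel of $F\otimes_A\Omega_{A/K}\to Q$ is the union of the kernels at the finite stages, so it is defined over $A$. Thus $Q=F\otimes_AQ_A$ for a quotient $Q_A$ of $\Omega_{A/K}$. The natural derivation $F\to F\otimes_AQ_A$ kills $B$ and extends the natural derivation $A\to Q_A$.

Let $(F',B')$ be a conjugate of $(F,B)$ over $A$ with $F'\downarrow_AF$. It carries the corresponding derivation $F'\to F'\otimes_AQ_A$, which kills $B'$.

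The two derivations agree on $A$, and $F,F'$ are algebraically independent over $A$. Since the characteristic is zero, they have a common extension $FF'\to FF'\otimes_AQ_A$. This extension kills $BB'$ and commutes with $\Delta$. It induces a surjection of differential modules
$$\Omega_{FF'/BB'}\to FF'\otimes_AQ_A.$$
Since $FF'=BB'A_0$, we obtain
$$e(A_0/BB')\ge e(Q)=e(A_0/B)=e(A_0/B').$$

By (6) and its conjugate, $A_0\downarrow_BB'$ and $A_0\downarrow_{B'}B$. So the types of $A_0$ over $B$ and over $B'$ have the same canonical base, and $B=B'$. As $B\downarrow_AB'$, we conclude that $B\subseteq\mathrm{acl}(A)$. ∎

*Proof of Theorem C.* Take $A_0=K\langle a\rangle$. By $\omega$-stability, $B=\mathrm{acl}(Kc)$ for a finite tuple $c$. Assertion (1) holds because $c\in L'$, and (2) is Proposition 5.1(a).

The module $Q_{\mathbb U}$ is pure by §2.2. Apply Proposition 4.1 inductively over $A_n$, with $M=\Omega_{A_n/K}$. It shows that each $A_{n+1}/A_n$ is finitely generated, has finite $e$, and is $\Sigma_\tau$-analysable. By Proposition 5.1(b), $c$ is algebraic over some $A_n$. This gives (3). ∎

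## 6. The dichotomy

The realisations of a stationary regular type form a pregeometry under forking closure $\mathrm{cl}$. The type is locally modular if and only if some nonforking extension has modular pregeometry. This property is invariant under nonorthogonality [Pi, Chapter 7].

*Proof of Theorem A.* Take $p$ over an $\aleph_1$-saturated model $K$. Let $\tau$ be least such that $p$ is nonorthogonal to a type of $\Delta$-type at most $\tau$. Suppose $p$ is orthogonal to the generic type of every $\mathbb U^{\mathfrak g}$. When $\mathfrak g$ has codimension $\tau$, the nongeneric elements of $\mathbb U^{\mathfrak g}$ are negligible. So $p$ is foreign to $\Sigma_\tau$.

**Claim.** *Let $a$ and $b$ each be a finite independent tuple of realisations of $p$. If $a$ depends on $b$ over $K$, then $\mathrm{cl}(a)\cap\mathrm{cl}(b)\ne\emptyset$.*

By Fact 2.3(a), each coordinate $a_i$ has a tuple $a_i'\in\mathrm{acl}(Ka_i)\setminus K$ of $\Delta$-type at most $\tau$ over $K$. The type $\mathrm{tp}(a_i/Ka_i')$ is a forking extension of $p$, so $p$ is foreign to it. It follows that $a'=(a_i')_i$ depends on $b$ over $K$.

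Apply Theorem C to $a'$ and $L=K\langle b\rangle$. We get $c$ with $a'\downarrow_{Kc}b$, such that $p$ is foreign to both $\mathrm{tp}(c/Ka')$ and $\mathrm{tp}(c/Kb)$.

If $\mathrm{tp}(c/K)$ were orthogonal to $p$, we would have $c\downarrow_Ka$, and hence $a'\downarrow_Kb$. So it is nonorthogonal to $p$. Since $K$ is $\aleph_1$-saturated, some realisation $z$ of $p$ depends on $c$ over $K$ [Pi, §1.4]. By foreignness, $z$ can be independent neither from $a'$ nor from $b$. So $z\in\mathrm{cl}(a)\cap\mathrm{cl}(b)$, proving the claim.

Now suppose $x\in\mathrm{cl}(y,b)$, where $x,y$ are independent and lie outside $\mathrm{cl}(b)$. The claim gives $z\in\mathrm{cl}(x,y)\cap\mathrm{cl}(b)$. Then $z\notin\mathrm{cl}(y)$, so $x\in\mathrm{cl}(y,z)$ by exchange. This is the standard criterion for modularity. Thus $p$ is locally modular.

Uniqueness of $\mathfrak g$ follows from Lemma 2.2(b) and transitivity of nonorthogonality on regular types.

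Finally, the generic type of $\mathbb U^{\mathfrak g}$ is not modular over any base. Take independent generics $u,v,x$ and put $y=ux+v$. The sets $\mathrm{cl}(u,v)$ and $\mathrm{cl}(x,y)$ are dependent. A common point $z$ would also lie in $\mathrm{cl}(x',y')$, for an independent conjugate $(x',y')$ of $(x,y)$ over $u,v,z$. This is impossible, since $x,y,x',y'$ are independent. ∎

For linear systems we get an explicit criterion, together with a description of all nonlinear relations among solutions.

**Corollary 6.1.** *Let $M_{\mathbb U}$ be critical, and let $G$ be its group of solutions. The generic type of $G$ is locally modular if and only if $M_{\mathbb U}$ has no horizontal vector.*

*In that case, let $a\in G^n$, and let $K$ be any $\Delta$-field over which $M$ is defined. Then, over a negligible extension of $K$, the tuple $a$ is generic in a coset of a definable subgroup of $G^n$.*

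*Proof.* If $v$ is horizontal and $g$ is generic, then $g(v)$ is generic in a field $\mathbb U^{\mathfrak g}$. Conversely, suppose a generic $g$ depends on a generic $f\in\mathbb U^{\mathfrak g}$. The modules generated by their differentials intersect nontrivially, so $M_{\mathbb U}$ and $D/D\mathfrak g$ share a nonzero submodule. Then $\mathfrak g$ has codimension $\tau$, and Lemma 2.2(a) gives a horizontal vector. Theorem A now yields the first assertion.

For the second, put $F=K\langle a\rangle$ and $Q=\Omega_{F/K}/\Omega_{F/K}^{\rm neg}$. Let $R$ be the kernel of $M^n_F\to Q$, and $E\subseteq F$ its field of definition over $K$.

The pure module $Q_{\mathbb U}$ has a filtration whose factors are quotients of $M_{\mathbb U}$. So each nonzero submodule of $Q_{\mathbb U}$ has a nonzero submodule embedding in $M_{\mathbb U}$. By Lemma 2.2(a), $Q_{\mathbb U}$ has no horizontal vector. By (5) and Theorem D, $\mathbb U\otimes\Omega_{E/K}$ has no nonzero pure quotient. Thus $E$ is negligible over $K$.

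Let $K'$ be generated over $E$ by the values of $a$ on $R\cap M_E^n$. Their differentials vanish in $Q$, so $K'$ is negligible over $K$. The module $\Omega_{F/K'}$ is a quotient of $M^n_F/R=Q$ with the same value of $e$. By purity it equals $Q$. So $a$ is generic over $K'$ in a coset of the solution group of $Q$. ∎

For example, let $P$ be an operator whose symbol, for some positive weight, is irreducible and nonlinear. The module $D/DP$ is critical, since its graded module is a domain. It has no horizontal vector $v$, by Lemma 3.2 applied to $v\otimes v$. So the corollary applies to the heat equation in any number of space variables, and to the wave and Laplace equations for $m\ge3$. Arbitrary terms of lower weight, with variable coefficients, may be added.

## 7. Adding an automorphism

Now let $(\mathbb U,\Delta,\sigma)$ be a saturated model of $\mathrm{DCF}_{0,m}\mathrm A$. A *$\sigma$-field* is a $\Delta$-field $K$ with $\sigma K=K$. Write $K\langle a\rangle_\sigma$ for the $\sigma$-field generated by $a$ over $K$.

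By [LS1, Chapter 5], the theory is supersimple and eliminates imaginaries, and independence is algebraic independence of the generated $\sigma$-fields. The reduct $(\mathbb U,\Delta)$ is a saturated model of $\mathrm{DCF}_{0,m}$. The function $e$ and the terms $\Delta$-type, negligible and pure keep their meaning from this reduct.

The automorphism acts on foliations through their coefficients. Let $\mathfrak g$ be defined over a $\sigma$-field $K$, and let $f\in\mathbb U^{\mathfrak g}$ be generic over $K$ in the reduct. The generic types in Theorem B are the following.

- If the $\sigma^kf$, for $k\in\mathbb Z$, are independent over $K$ in the reduct, then $\mathrm{tp}(f/K)$ is generic in $\mathbb U^{\mathfrak g}$.
- If $\mathfrak g$ has period $r$ and $\sigma^rf=f$, then $\mathrm{tp}(f/K)$ is generic in $\mathbb U^{\mathfrak g}\cap\mathrm{Fix}(\sigma^r)$. Here $f,\dots,\sigma^{r-1}f$ are independent in the reduct by Lemma 2.2(b).

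### 7.1. Modules with an automorphism

A *$\sigma$-module* over $K$ is a module over the Noetherian ring $D_K[\sigma^{\pm1}]$. A *$\sigma$-solution* is a solution commuting with $\sigma$. Generic $\sigma$-solutions exist over every algebraically closed $\sigma$-field, again by embedding the fraction field of the symmetric algebra.

For $r\ge1$, the structure $(\mathbb U,\Delta,\sigma^r)$ is also a saturated model of $\mathrm{DCF}_{0,m}\mathrm A$. To verify the geometric axiom of [LS1, §5.2] for $W\subseteq V\times V^{\sigma^r}$, apply the axiom for $\sigma$ to $V\times V^\sigma\times\dots\times V^{\sigma^{r-1}}$. Use the correspondence defined by $y_i=x_{i+1}$ for $i<r-1$ and $(x_0,y_{r-1})\in W$.

Call $v\ne0$ *$\sigma$-horizontal* if there are $r\geq 1$ and a foliation $\mathfrak g$ of codimension $\tau$ with
$$\sigma^r\mathfrak g=\mathfrak g,\qquad\mathfrak gv=0,\qquad\sigma^rv=v.$$

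**Lemma 7.1.**

(a) *If $\sigma\mathfrak g=\mathfrak g$, there is an adapted basis commuting with $\sigma$.*

(b) *Suppose $\sigma\mathfrak g=\mathfrak g$. In a $\sigma$-module over $\mathbb U$, every nonzero finite-dimensional subspace stable under $\mathfrak g$ and $\sigma$ contains a nonzero vector killed by $\mathfrak g$ and fixed by $\sigma$.*

(c) *If a $\sigma$-module is generated by a $\sigma$-horizontal vector, every nonzero $\sigma$-submodule contains one.*

*Proof.* (a) Let $(x,y)$ be a generic $\sigma$-solution of $(D/D\mathfrak g)^\tau\oplus D^{m-\tau}$, where $\sigma$ fixes the generators. Its Jacobian is nonzero by genericity and Fact 2.1(a). The dual basis has $\sigma$-fixed coefficients.

(b) In a basis killed by $\mathfrak g$, the map $\sigma$ has a matrix $J\in\mathrm{GL}_n(\mathbb U^{\mathfrak g})$. We need a nonzero $f\in(\mathbb U^{\mathfrak g})^n$ with $\sigma f=J^{-1}f$. Take a generic $\sigma$-solution of $(D/D\mathfrak g)^n$, with $\sigma$ acting on the generators by $J^{-1}$.

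(c) Let $v$ be the generator, with $r,\mathfrak g$ as in the definition. Filter the module by $N_i=\sum_{j\le i}D\sigma^jv$, for $0\le i<r$. A nonzero $\sigma$-submodule has a nonzero $\sigma^r$-submodule embedding in some $N_i/N_{i-1}$. This quotient is an increasing union of finite-dimensional spaces stable under $\sigma^i\mathfrak g$ and $\sigma^r$. Apply (b) to $\sigma^r$. ∎

**Proposition 7.2.** *Let $M,N$ be pure $\sigma$-modules over $\mathbb U$. Suppose $0\neq b\in M\otimes N$ generates a $\sigma$-module with finite $e$. Then $N$ contains a $\sigma$-horizontal vector.*

*Proof.* We may replace $\sigma$ by a power at any point.

Consider chains in $M$ that are stable under some power of $\sigma$ and have nonzero pure quotients. Their lengths are at most $e(M)$. Choose a longest one, and pass to a factor as in the proof of Theorem D. We may then assume:

$(*)$ *Every nonzero submodule of $M$ stable under $\sigma^{\pm r}$, for some $r\ge1$, has negligible quotient.*

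Apply Theorem D to finitely generated submodules of $M$ and $N$, with the factors interchanged. It gives $0\ne u\in M$ killed by a foliation $\mathfrak g$ of codimension $\tau$. By purity, $D\sigma^ku\cong D/D(\sigma^k\mathfrak g)$. Since $e(M)<\infty$, Lemma 2.2(b) shows that $\mathfrak g$ has finite period. We may assume $\sigma\mathfrak g=\mathfrak g$, and we choose an adapted basis $X,Y$ commuting with $\sigma$.

We will construct a filtration of $M$ that $\sigma$ shifts by a constant. Let $\mathcal K$ be the skew field of fractions of $\mathbb U[X]$, with its order function $\operatorname{ord}$. The automorphism $\sigma$ and the derivations $[Y_j,\cdot]$ extend to $\mathcal K$. The former preserves order, and the latter do not increase it.

The $\mathbb U[X]$-torsion of $M$ is a $\sigma$-submodule, because $Pv=0$ implies $PY_jv=-[Y_j,P]v$. It meets $Du$ trivially, so it is zero by $(*)$. Thus $M$ embeds in $\widehat M=\mathcal K\otimes_{\mathbb U[X]}M$, on which $\sigma$ and the $Y_j$ act.

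The space $\widehat M$ has dimension at most $e(M)$. It is spanned by the $\sigma^ku$, by $(*)$ and because negligible modules are $\mathbb U[X]$-torsion. So it has a basis $u,\sigma u,\dots,\sigma^{n-1}u$, with
$$\sigma^nu=\sum_{i<n}q_i\sigma^iu,\qquad q_0\ne0.$$
Define
$$\lambda=\max_{i<n}\frac{\operatorname{ord}q_i}{n-i},\qquad\nu_0\Big(\sum_{i<n}f_i\sigma^iu\Big)=\max_{i<n}(\operatorname{ord}f_i+i\lambda).$$
Then $\nu_0(\sigma v)\le\nu_0(v)+\lambda$ and $\nu_0(Y_jv)\le\nu_0(v)$.

We claim that $\nu_0(\sigma^ku)=k\lambda$ for all $k\ge0$. Let $i_0$ be the least index attaining the maximum that defines $\lambda$. Call an index *leading* for $v\neq0$ if it attains $\nu_0(v)$. Suppose all leading indices of $v$ are at least $i_0$.

- If $n-1$ is not leading, applying $\sigma$ shifts the leading indices by one.
- If $n-1$ is leading, the term of $\sigma v$ with index $i_0$ has value $\nu_0(v)+\lambda$, and all earlier terms have smaller value.

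In both cases $\nu_0(\sigma v)=\nu_0(v)+\lambda$, and all leading indices of $\sigma v$ are at least $i_0$. Starting with $v=\sigma^{i_0}u$ proves the claim.

Now take the decreasing limit
$$\nu(v)=\lim_{k\to\infty}\big(\nu_0(\sigma^kv)-k\lambda\big)\in(\mathbb Z+\mathbb Z\lambda)\cup\{-\infty\}.$$
It is ultrametric and satisfies
$$\nu(u)=0,\quad\nu(qv)=\operatorname{ord}q+\nu(v),\quad\nu(Y_jv)\le\nu(v),\quad\nu(\sigma v)=\nu(v)+\lambda.$$
The elements of $M$ with $\nu=-\infty$ form a $\sigma$-submodule meeting $Du$ trivially. It is zero by $(*)$.

So $\nu$ defines a filtration as in Lemma 3.4. Its graded module is torsion-free over $\mathbb U[\xi]$, and every nonzero element of $M\otimes N$ has a nonzero symbol. Apply that lemma to the $\sigma$-module $H$ generated by $b$. The resulting $W\subseteq N$ is nonzero, finite-dimensional and $\mathfrak g$-stable. Since $\sigma$ shifts the filtration and preserves $H$, minimality gives $\sigma W=W$. Lemma 7.1(b) finishes the proof. ∎

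Let $\Sigma_\tau^\sigma$ consist of the negligible types and the fields $\mathbb U^{\mathfrak g}\cap\mathrm{Fix}(\sigma^r)$, where $\mathfrak g$ has codimension $\tau$ and $\sigma^r\mathfrak g=\mathfrak g$.

**Proposition 7.3.** *Let $M$ be a finitely generated $\sigma$-module over a $\sigma$-field $K$, with $e(M)<\infty$. Let $R\subseteq M_{\mathbb U}$ be a $\sigma$-submodule with pure quotient. Its field of definition $E$ is a finitely generated $\sigma$-field extension of $K$, $e(E/K)<\infty$, and $\mathrm{tp}(E/K)$ is $\Sigma^\sigma_\tau$-analysable.*

*Proof.* The field $E$ is $\sigma$-stable by its minimality. Follow the proof of Proposition 4.1 with $\sigma$-fields, $\sigma$-modules and $\sigma$-solutions. Finite generation and criticality now refer to $\sigma$-modules. Critical series exist by the same induction, and critical $\sigma$-modules are pure because negligible parts are $\sigma$-stable.

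Step 1 uses only Noetherianity and the existence of generic solutions. In Step 2, the map $\beta$ commutes with $\sigma$. Proposition 7.2 therefore gives a filtration of $\Omega$ whose factors are negligible or generated by $\sigma$-horizontal vectors.

Step 3 uses Fact 2.3 and the extension, symmetry and transitivity of independence. It does not use stationarity. Lemma 7.1(c) replaces Lemma 2.2(a), so the final element $f=g(v)$ lies in $\mathbb U^{\mathfrak g}\cap\mathrm{Fix}(\sigma^r)$. ∎

### 7.2. Proof of Theorem B

Let $p$ be regular, and let $\mathrm{cl}_p(A)$ be the set of $c$ such that $p$ is foreign to $\mathrm{tp}(c/A)$. In a simple theory, local modularity is formulated with this closure. It means that $\mathrm{cl}_p(Ka)$ and $\mathrm{cl}_p(Kb)$ are independent over their intersection, for all finite tuples $a,b$ of realisations of $p$ and all $K$ containing its domain. We may take $K$ to be an algebraically closed $\sigma$-field.

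We use the standard fact that $A\downarrow_CB$ implies $\mathrm{cl}_p(AC)\downarrow_{\mathrm{cl}_p(C)}\mathrm{cl}_p(BC)$, for $C$ containing the domain of $p$ [Wa, §3.5]. So it suffices to find a tuple $a'$ and a $\sigma$-field $B\supseteq K$ with
$$\mathrm{cl}_p(Ka')=\mathrm{cl}_p(Ka),\qquad B\subseteq\mathrm{cl}_p(Ka')\cap\mathrm{cl}_p(Kb),\qquad a'\downarrow_Bb.\tag{7}$$

Assume $p$ is orthogonal to all the generic types in Theorem B. Let $\tau$ be least such that $p$ is nonorthogonal to a type of $\Delta$-type at most $\tau$. Then $p$ is foreign to the negligible types. Call the type of $u$ over a $\sigma$-field $K'$ *bounded* if $e(K'\langle u\rangle_\sigma/K')<\infty$. Put $L=K\langle b\rangle_\sigma$.

**Case 1: $p$ is not foreign to the bounded types.**

Apply Fact 2.3(a) to each coordinate of $a$ over the domain of $p$, and use regularity as in §6. This gives $a'$ with $\mathrm{cl}_p(Ka')=\mathrm{cl}_p(Ka)$, such that $A_0=K\langle a'\rangle_\sigma$ has finite $e$ over $K$.

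If $\mathfrak g$ has codimension $\tau$ and period $r$, each element of $\mathbb U^{\mathfrak g}\cap\mathrm{Fix}(\sigma^r)$ is generic or negligible. So $p$ is foreign to this field. It is then foreign to its finite extensions $\mathbb U^{\mathfrak g}\cap\mathrm{Fix}(\sigma^{kr})$. Thus $p$ is foreign to $\Sigma^\sigma_\tau$.

The construction of §5 is canonical in $K,A_0,L$. Hence $B$ and the $A_n$ are $\sigma$-fields, and the kernels used there are $\sigma$-submodules. By Propositions 7.3 and 5.1(b), $B$ is $\Sigma^\sigma_\tau$-analysable over $A_0$. It is negligible over $L$, and $A_0\downarrow_BL$. This gives (7).

**Case 2: $p$ is foreign to the bounded types.**

Let $\mathfrak g$ have codimension $\tau$. Every nongeneric type of an element $f\in\mathbb U^{\mathfrak g}$ is bounded. This is clear if $f$ is negligible. Otherwise, take the least $k$ such that $f,\dots,\sigma^kf$ are dependent in the reduct. Each endpoint is negligible over the other $k$ terms. By shifting, all iterates of $f$ are negligible over $f,\dots,\sigma^{k-1}f$. It follows that $p$ is foreign to $\Sigma_\tau$.

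As in Case 1, choose $a'$ with $\mathrm{cl}_p(Ka')=\mathrm{cl}_p(Ka)$, now of $\Delta$-type at most $\tau$. Put $A_0=K\langle a'\rangle_\sigma$. Apply Theorem C in the reduct to each finite tuple from $A_0$. Let $B$ be the $\sigma$-field generated by $K$ and all the resulting tuples $c$.

Then $B$ is negligible over $L$, and Theorem C(2) gives $A_0\downarrow_BL$. Every finite tuple from $B$ is $\Sigma_\tau$-analysable over $A_0$ in the reduct, because $\sigma$ preserves $A_0$ and $\Sigma_\tau$.

It remains to show that $B\subseteq\mathrm{cl}_p(A_0)$. Let $A\supseteq A_0$ be an algebraically closed $\sigma$-field. Let $z$ realise a nonforking extension of $p$ to $A$, and put $Z=A\langle z\rangle_\sigma$. We must show $Z\downarrow_AB$. By Fact 2.3(b), it suffices to show that the type of $Z$ over $A$ is foreign to $\Sigma_\tau$ in the reduct.

So let $K'\supseteq A$ be a $\Delta$-field independent from $Z$ over $A$ in the reduct, and let $u$ realise a member of $\Sigma_\tau$ over $K'$. By extension, $K'$ has a conjugate over $A$ generating a $\sigma$-field $K''$ that is independent from $Z$ over $A$. By stationarity in the reduct, a $\Delta$-automorphism fixing $Z$ moves $K'$ to this conjugate. We may therefore assume $K'\subseteq K''$.

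Since $p$ is foreign to $\Sigma_\tau$, we have $Z\downarrow_{K''}u$. Hence $Z\downarrow_{K'}u$ in the reduct, as required. This proves (7) and Theorem B. ∎
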